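\documentclass[11pt]{amsart}
\usepackage{amssymb,bm,mathrsfs}
\usepackage{hyperref}

\newcommand{\co}{\mathcal O}
\newcommand{\kk}{{\bm k}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
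\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title[The linear AFL in odd dimension]{The linear arithmetic fundamental lemma in every odd dimension over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the basic Rapoport--Zink space of height $2h$ and odd dimension $d$ over a $p$-adic field, two actions of the unramified quadratic extension cut out cycles of complementary dimension. For an elliptic pair of actions, we show that the intersection number is $\binom{h-1}{(d-1)/2}$ times the central derivative of a Guo--Jacquet orbital integral. The case $d=1$ is the linear arithmetic fundamental lemma. The proof turns the intersection number into a Lefschetz trace on a Witt vector affine Springer fiber.
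\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We prove an arithmetic fundamental lemma for quadratic cycles on basic Rapoport--Zink spaces for $\GL_{2h}$ in mixed characteristic, for all $h$ and for formal modules of every odd dimension. In dimension one the space is Lubin--Tate space, and the identity was conjectured in \cite{Li,HL}.

\subsection{An intersection problem}

Let $F$ be a finite extension of $\Q_p$, with integers $\co$, uniformizer $\pi$, and residue field of order $q$. We assume that $p$ is odd or that $F=\Q_p$; this is used only to quote the theory of displays. Let $\breve\co\subset\breve F$ be the completed maximal unramified extension, with residue field $\kk$, and let $K\subset\breve F$ be the unramified quadratic extension of $F$.

Fix integers $0\le a<h$, and put $d=2a+1$. Let $\mathscr G$ be an isoclinic strict formal $\co$-module over $\kk$ of height $2h$ and dimension $d$. Its algebra $B$ of quasi-endomorphisms is central simple over $F$, with invariant $\pm d/2h$. The Rapoport--Zink space $X$ of formal $\co$-modules with a quasi-isogeny from $\mathscr G$ is formally smooth over $\breve\co$ of relative dimension $d(2h-d)$.

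Suppose we are given embeddings $\Phi_1,\Phi_2:K\to B$. On the closed locus of $X$ where $\Phi_i(\co_K)$ acts by endomorphisms, the Lie algebra splits as $\Lie_0\oplus\Lie_1$, where $\co_K$ acts on $\Lie_1$ through $\co_K\subset\breve\co$ and on $\Lie_0$ through the conjugate map. Let $Y_i^+$ and $Y_i^-$ be the parts of this locus on which the ranks are $(a,a+1)$ and $(a+1,a)$. They are formally smooth over $\breve\co$ of relative dimension
\[
g=a(h-a)+(a+1)(h-a-1).
\]
As $2g+1=d(2h-d)$, they have half the dimension of $X$.

We call $(\Phi_1,\Phi_2)$ \emph{elliptic} if it is regular semisimple in the sense of \cite[\S 2.5]{HL}, and its centralizer $L\subset B$, an \'etale algebra of degree $h$, is a field. If $d$ is prime to $h$ then $B$ is a division algebra, and every regular semisimple pair is elliptic. For an elliptic pair, choose a uniformizer $\pi_L\in L$ and define
\begin{equation}\label{def I}
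I(\Phi_1,\Phi_2)=\chi\big(\pi_L^\Z\backslash X,\ \co_{Y_1^+}\otimes^{\mathbb L}\co_{Y_2^+\sqcup Y_2^-}\big).
\end{equation}
The intersection is a proper scheme (Lemma \ref{lem:proper}), so this is finite. For $d>1$ we cannot assume that the intersection is Artinian, which is why the tensor product is derived.

\subsection{The fundamental lemma}

Let $\Phi_0,\Phi_3:F\times F\to M_{2h}(F)$ be a pair of embeddings matching $(\Phi_1,\Phi_2)$; this notion is recalled in \S\ref{ss:sz}. Let $H_0,H_3\subset\GL_{2h}(F)$ be their centralizers, and choose $g_i$ so that $\Phi_i(\co\times\co)$ preserves $g_i\co^{2h}$. The orbital integral of \cite[\S 3.2]{HL}, which goes back to Guo \cite{Guo}, is
\[
O_{(\Phi_0,\Phi_3)}(\mathbf 1;s,\eta)=\int_{L^\times\backslash H_0\times H_3}\mathbf 1(g_0^{-1}h_0^{-1}h_3g_3)\,|h_0|^s\,\eta(h_3)\,dh_0\,dh_3 .
\]
Here $\mathbf 1$ is the characteristic function of $\GL_{2h}(\co)$, the characters are $|(A,A')|=|\det A/\det A'|$ and $\eta(h_3)=(-1)^{\ord\det h_3}$, and maximal compact subgroups have volume one.

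\begin{bigtheorem}\label{thmA}
For every $h$, every odd $d=2a+1<2h$, and every elliptic pair,
\[
I(\Phi_1,\Phi_2)=\binom{h-1}{a}\cdot\frac{\pm1}{\log q}\,\frac{d}{ds}O_{(\Phi_0,\Phi_3)}(\mathbf 1;s,\eta)\Big|_{s=0}.
\]
\end{bigtheorem}

The sign depends on the choices made in the orbital integral; \eqref{final} is a version without it. For $d=1$, Theorem \ref{thmA} is the conjecture of \cite[\S 4.5]{HL} with $K_1=K_2=K$, which is the linear arithmetic fundamental lemma of \cite{Li} for the unit Hecke function. As a consequence, the integral formula of \cite[Theorem A]{HL} also extends to all odd dimensions (Corollary \ref{cor:integral}). We do not treat ramified quadratic extensions, other Hecke functions, or non-elliptic pairs.

The proof passes through the following result. When the intersection is nonempty, we attach to the pair a proper perfect space $\cX$, which is a Witt vector affine Springer fiber modulo a lattice (\S\ref{ss:springer}), and an operator $\mathbf T$ on its cohomology (\S\ref{ss:lefschetz}).

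\begin{bigtheorem}\label{thmB}
We have $I(\Phi_1,\Phi_2)=\sum_i(-1)^i\Tr\big(\mathbf T\mid H^i(\cX,\overline\Q_\ell)\big)$.
\end{bigtheorem}

\subsection{Earlier work}

For $d=1$, Li \cite{Li} expressed the intersection number as an integral over $\GL_{2h}(\co)$, and Howard and Li \cite{HL} did the same for two different quadratic extensions. The fundamental lemma for $h=1$ amounts to Gross's theorem on canonical liftings \cite{Gro}, and the case $h=2$ is in \cite{Li2,Li3}. Li and Mihatsch \cite{LM1} reduced the non-basic one-dimensional case to the basic one, and inner forms are studied in \cite{LM2,HM}. We know of no proof in the literature for $h>2$.

The formulas of \cite{Li,HL} rest on approximating the Lubin--Tate tower by a power of the formal module. This is special to dimension one, and the proofs of Theorems \ref{thmA} and \ref{thmB} make no use of it.

The global cycles modeled by $Y_i^\pm\subset X$ come from a hermitian space over a quartic CM field, of signatures $(h-a,a)$ and $(h-a-1,a+1)$, and lie on a unitary Shimura variety of signature $(2h-d,d)$. They are special pairs in the arithmetic middle dimension, in the sense of Zhang \cite[\S 3.1]{Zha}. Our results are purely local.

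\subsection{The method}

Over function fields, intersection numbers on spaces of shtukas are traces of Frobenius composed with a Hecke correspondence \cite{YZ,FYZ}. In mixed characteristic the relevant Hecke correspondences exist only on perfect schemes, while \eqref{def I} counts nilpotents, including nilpotents in the direction of $\pi$.

In \S\ref{s:displays} we cut out the intersection by the equations of a truncated display. Over a perfectoid base these become congruences modulo $\xi\varphi^{-1}(\xi)\cdots\varphi^{1-r}(\xi)$, where $\xi$ defines the untilt. Perfect geometry sees congruences modulo $\pi^r$ instead. The main observation, in \S\ref{s:special}, is that the first half of either system already confines its solutions to the special fiber, where the two second halves agree. The two systems therefore have the same Euler class. After that exchange, Varshavsky's contraction argument \cite{Var} applies, and \S\ref{s:lefschetz} gives Theorem \ref{thmB} up to a scalar.

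In \S\ref{s:trace} we compute the trace using the categorical trace of the Satake category, as developed by Xiao and Zhu \cite{XZ,Zhu2} following V.~Lafforgue; a related use of cyclic symmetry occurs in Ng\^o's work on base change \cite{Ngo}. The geometric input is a mixed characteristic analogue, for $\GL_h$, of a theorem of Yun \cite{Yun} on affine Springer fibers. We prove it by moving a modification into characteristic zero, an idea that appears in \cite{HKW,Wu}. Finally, \S\ref{s:end} determines the scalar from one example.

\subsection{Conventions}

Fix a prime $\ell\ne p$, and omit Tate twists. The coefficient ring $\Lambda$ is $\overline\Q_\ell$, except on v-stacks. There we work with $\Z/\ell^i\Z$, and pass to the limit after returning to the finite cohomology groups of algebraic stacks. Traces on cohomology are alternating traces.

For closed subsets $\Sigma'\subset\Sigma\subset\cY$ and a complex $\mathcal F$ on $\cY$, we use the cup product $H^*_\Sigma(\cY)\otimes H^*_{\Sigma'}(\Sigma,\mathcal F)\to H^*_{\Sigma'}(\cY,\mathcal F)$. We write $\omega$ for dualizing complexes, $H_0(V)=H^0(V,\omega_V)$, and
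\[
\delta_V\in H^0_\Delta(V\times V,\omega_V\boxtimes\Lambda)=\Hom(\Lambda_V,\Lambda_V)
\]
for the class of the identity. All of these are unchanged by perfection. The orientation $\omega_f\cong\Lambda[2\dim f]$ of a smooth morphism $f$ does depend on its scheme structure.

\section{Reduction to a single endomorphism}

We rewrite both sides of Theorem \ref{thmA} in terms of one conjugate-linear endomorphism.

\subsection{The elements $\mathbf s$ and $z$}\label{ss:sz}

Let $E$ be $K$ or $F\times F$, and write $\co_E=\co[y]$. For a pair $(\Phi,\Phi')$ of embeddings of $E$ into a central simple algebra of degree $2h$, put
\[
\mathbf s=\frac{(\Phi(y)-\Phi'(\bar y))^2}{(y-\bar y)^2},\qquad
z=\frac{\Phi(y)\Phi'(y)-\Phi'(y)\Phi(y)}{(y-\bar y)^2},\qquad \gamma=z^2 .
\]
These $\mathbf s$ and $z$ are the first components of the elements $\mathbf s$ and $\mathbf t$ of \cite[\S 2.2]{HL}. By \cite[\S\S 2.2--2.3]{HL}, $\mathbf s$ commutes with both images, $z$ is conjugate-linear for both, and $\gamma=\mathbf s(\mathbf s-1)$. Splitting $\Phi'(y)$ into its linear and conjugate-linear parts for $\Phi$ gives
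\begin{equation}\label{Phi'}
\Phi'(y)=\Phi(\bar y)+\Phi(y-\bar y)(\mathbf s+z).
\end{equation}
The pair is regular semisimple if $z$ is invertible and $L=F[\mathbf s]$ is \'etale of degree $h$. The two images then generate the centralizer of $L$, which is a quaternion algebra over $L$ \cite[\S 2.5]{HL}. Two such pairs \emph{match} if their elements $\mathbf s$ have the same minimal polynomial.

\begin{lemma}\label{lem:odd}
For an elliptic pair $(\Phi_1,\Phi_2)$, the integer $m=\ord_F(\mathrm{Nm}_{L/F}\gamma)$ is odd. If $\mathbf s\notin\co_L$, both sides of Theorem \ref{thmA} vanish. If $\mathbf s\in\co_L$, then $\gamma$ is topologically nilpotent and $\co[\mathbf s]=\co[\gamma]$.
\end{lemma}

\begin{proof}
The centralizer of $L$ in $B$ has invariant $d/2=1/2$, and it is the cyclic algebra $(K\otimes L,\gamma)$. Hence the residue degree $f$ of $L/F$ and $\ord_L(\gamma)$ are both odd, and so is their product $m$.

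As $(y-\bar y)^2$ is a unit, $\mathbf s$ preserves every lattice that is stable under both copies of $\co_E$. If $\mathbf s\notin\co_L$ there is no such lattice on either side. If $\mathbf s\in\co_L$, then $\gamma$ has positive valuation, so $\mathbf s$ is congruent to $0$ or $1$. Hensel's lemma makes it a power series in $\gamma$.
\end{proof}

From now on we assume $\mathbf s\in\co_L$, and write $m=2j+1$. By \eqref{Phi'}, on each side the two copies of $\co_E$ generate the same order as $\Phi(\co_E)$ and $z$.

\subsection{The orbital integral}

Let $N_i$ be the number of $\pi_L^\Z$-orbits of chains $M\supset M'\supset\gamma M$ of $\co$-lattices in $L$ with $M/M'$ of length $i$. Put
\[
\partial(\gamma)=\sum_{i=0}^j(-1)^i(m-2i)N_i .
\]

\begin{proposition}\label{prop:orbital}
We have $\frac d{ds}O_{(\Phi_0,\Phi_3)}(\mathbf 1;s,\eta)|_{s=0}=\pm\partial(\gamma)\log q$.
\end{proposition}

\begin{proof}
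The integral is a sum over the $\pi_L^\Z$-orbits of lattices in $F^{2h}$ that are stable under both copies of $\co\times\co$. These are the $z$-stable lattices $M_0\oplus M_1$ graded by $\Phi_0$, and they correspond to the chains $M_0\supset zM_1\supset\gamma M_0$. If $i$ is the length of $M_0/zM_1$, the weight $|h_0|^s\eta(h_3)$ is $(-q^{\pm s})^i$ times a factor $\pm q^{cs}$ that is independent of the lattice. The bijection $(M,M')\mapsto(M',\gamma M)$ shows that $N_i=N_{m-i}$. Therefore $\sum_{i=0}^m(-1)^iN_i=0$ and $\sum_{i=0}^m(-1)^iiN_i=-\partial(\gamma)$.
\end{proof}

\subsection{The affine Springer fiber}\label{ss:springer}

Put $Y=Y_1^+$, and let $J\subset B^\times$ be the centralizer of $\Phi_1(K)$. Call $z\in B$ \emph{admissible} if it is conjugate-linear for $\Phi_1$, and $\gamma=z^2$ is nonzero, topologically nilpotent, and generates a field $L$ of degree $h$. We keep the notation $m=2j+1$ for any such $z$, and write $P$ for the minimal polynomial of $\gamma$. Let $Z(z)\subset Y$ be the locus where $z$ is an endomorphism. We identify
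\[
Z=\pi_L^\Z\backslash Z(z)
\]
with the part of $Z(z)$ on which the quasi-isogeny has height in $[0,2f)$.

Let $W$ denote Witt vectors relative to $\co$, with Frobenius $\varphi$ and Verschiebung $\mathsf V$. Let $\Gr$ be the Witt vector Grassmannian \cite{Zhu1,BS} of lattices in $\breve L=L\otimes_F\breve F$. The group $\cT(S)=(L\otimes_\co W(S))^\times$ acts on it. We have $\cT=\Gamma\times\cT^+$, where $\cT^+(S)=(\co_L\otimes W(S))^\times$ is connected, and $\Gamma$ is the free abelian group on the components of $\pi_L$ in the factors of $\breve L$.

Let $\cX_i$ be the space of chains $M\supset M'\supset\gamma M$ in $\Gr$ with $M/M'$ of length $i$. The quotient $\Gamma\backslash\cX_i$ is a proper perfect algebraic space. Indeed, for a fixed $c$ every $\gamma$-stable $M$ lies between $\pi^c\co_LM$ and $\co_LM$, and $\Gamma$ acts simply transitively on the $\co_L$-stable lattices. See \cite{Chi} for the general theory of such spaces. Put
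\[
\cX=\Gamma\backslash\cX_j .
\]

Let $\mathbf D=\mathbf D_0\oplus\mathbf D_1$ be the covariant isocrystal of $\mathscr G$, graded by $\Phi_1$, and let $\dot F$ be the inverse of its Verschiebung. Both $\dot F$ and $z$ are odd. As $z^{-1}\dot F$ permutes the factors of $\breve L$ transitively, we may identify $\mathbf D_0=\breve L$, and then $z^{-1}\dot F=\beta\varphi$ for some $\beta\in\breve L^\times$. Through $M\mapsto(M_0,zM_1)$, we view $\cX_i$ as a space of $z$-stable graded lattices $M\subset\mathbf D$.

Let $\tau:\mathbf G\to\cX$ be the bundle of graded lattices $\pi M\subset Q\subset M$ with colengths $(a,a+1)$. Its fibers are products of two Grassmannians, of total dimension $g$. Let $\mathcal C\subset\mathbf G$ be the locus where $zQ\subset Q$. There $Q\in\cX_{j+1}$ and $\dot FQ\in\cX_j$, so we obtain a correspondence
\[
\tau,\sigma:\mathcal C\to\cX,\qquad \tau(M,Q)=M,\quad\sigma(M,Q)=\dot FQ .
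\]
In terms of chains, $\sigma$ passes to $Q$, applies $(M,M')\mapsto(M',\gamma M)$, and then applies $\beta\varphi$.

\begin{lemma}\label{lem:proper}
The formal scheme $Z$ is a proper scheme on which $\pi$ is nilpotent. Its perfection is the locus $\tau=\sigma$ in $\mathcal C$.
\end{lemma}

\begin{proof}
A point of $Z(z)(\kk)$ is a $z$-stable graded lattice $M$ such that $Q=\dot F^{-1}M$ lies between $\pi M$ and $M$, with colengths $(a,a+1)$. If $M\in\cX_i$, then $\dot FQ\in\cX_{m-i-1}$, so $i=j$. Write $\co_LM_0=\lambda\co_{\breve L}$ with $\lambda\in\Gamma$. Then $\varphi(\lambda)/\lambda$ is bounded, and so $\lambda$ is bounded modulo $\pi_L^\Z$. Hence $Z_{\rm red}$ is projective \cite[Ch.~2]{RZ}.

Conversely, suppose $\dot FQ=\lambda M$ with $\lambda\in\Gamma$. Comparing volumes shows that $\lambda$ has total degree zero, so it lies in $(\varphi-1)\Gamma$. Thus some $\Gamma$-translate of $M$ is a point of $Z(z)$, and it is unique modulo $\Gamma^\varphi=\pi_L^\Z$. The map from $Z^{\rm perf}$ to the locus $\tau=\sigma$ is therefore proper and bijective, and so is an isomorphism.

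If $Z$ were not a scheme, there would be an adic morphism $\Spf A\to Z$ with $A$ a complete discrete valuation ring with residue field $\kk$. If $A$ had characteristic zero, the isogeny $z$ would identify the generic fibers of $\Lie_0$ and $\Lie_1$, whose ranks differ. So $A=\kk[[t]]$. The generic isocrystal has height $2h$ and carries an action of a quaternion algebra over $L$. It has no proper nonzero stable subobject, and so it is isoclinic. An isoclinic $p$-divisible group over $\kk[[t]]$ is isogenous to a constant one \cite[2.17]{dJO}. Hence $\Spf A\to X$ factors through $X_{\rm red}$, a contradiction.
\end{proof}

\subsection{The virtual class}

Let $\Fil=\Fil_0\oplus\Fil_1$ be the Hodge filtration on $Y$. The bundle
\[
N=\Hom(\Fil_0,\Lie_1)\oplus\Hom(\Fil_1,\Lie_0)
\]
has rank $(h-a)(a+1)+(h-a-1)a=g+1$. For admissible $z$ define, using the Segre class,
\[
[Z]^\vir=\{c(N)\cap s(Z,Y)\}_0 .
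\]

\begin{lemma}\label{lem:virtual}
For the element $z$ attached to $(\Phi_1,\Phi_2)$, we have $I(\Phi_1,\Phi_2)=\deg[Z]^\vir$.
\end{lemma}

\begin{proof}
The locus in $Y$ where $\Phi_2(\co_K)$ acts is $Z(z)$. Replacing $\Phi_2$ by its Galois conjugate exchanges $Y_2^\pm$ and replaces $\mathbf s$ by $1-\mathbf s$, so we may assume $\mathbf s\equiv1$. Let $e_1$ and $e_2$ be the actions on $\Fil\oplus\Lie$, through $\Phi_1$ and $\Phi_2$, of a primitive idempotent of $\co_K\otimes\breve\co$. By \eqref{Phi'} they agree modulo the nilpotent ideal generated by $z$. Thus $e_1e_2+(1-e_1)(1-e_2)$ is invertible, and conjugates $e_2$ into $e_1$. It follows that $Y\cap Y_2^+=Z(z)$, that $Y\cap Y_2^-$ is empty, and that the normal bundle of $Y_2^+$ restricts to $N|_Z$.

By deformation to the normal cone, the alternating sum of the Tor sheaves is the derived restriction of $\co_C$ to the zero section, where $C\subset N|_Z$ is the normal cone of $Z$ in $Y$. As $\dim C=\mathrm{rank}\,N$, Riemann--Roch \cite[Theorem 18.3]{Ful} identifies its Euler characteristic with the degree of $0^![C]=[Z]^\vir$.
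\end{proof}

\section{Truncated displays}\label{s:displays}

We realize $[Z]^\vir$ as an Euler class on a smooth stack of finite type over $\breve\co$.

\subsection{The equations}

Over rings in which $\pi$ is nilpotent, formal $\pi$-divisible $\co$-modules are equivalent to nilpotent displays \cite{Zin,Lau,ACZ}. A point of $Y(S)$ thus gives a graded projective $W(S)$-module $M$, a graded submodule $Q$ with $M/Q=\Lie$, and an odd $\varphi$-linear map $\dot F:Q\to M$. In a homogeneous basis adapted to a normal decomposition, the display is given by an odd invertible matrix $U$. For a homogeneous endomorphism $x$ preserving $Q$, put
\begin{equation}\label{sigma}
x=\begin{pmatrix}A&B\\ \mathsf VC&D\end{pmatrix},\qquad
\sigma(x)=U\begin{pmatrix}\varphi A&\pi\varphi B\\ C&\varphi D\end{pmatrix}U^{-1}.
\end{equation}
Then $x$ is an endomorphism of the display if and only if $\sigma(x)=x$.

Put $G=\GL_h\times\GL_h$ and $n=2h^2$. Let $\fs_r$ be the group scheme of odd matrices over $W_r$, and let $\fa_r\subset\fs_r$ be the subgroup preserving $Q$. We have $\sigma:\fa_{r+1}\to\fs_r$, and we write $\tau:\fs_{r+1}\to\fs_r$ for the truncation.

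Let $\cS$ be the quotient stack of the matrices $U$ over $W_r$ by the subgroup of $G(W_{r+1})$ preserving $Q$. It is smooth over $\breve\co$ of relative dimension $g-n$. The map $Y\to\cS$ is formally smooth of relative dimension $n$, because matrices lift along $W\to W_r$ and quasi-isogenies lift uniquely. Over $\cS$ we have
\[
\cK\subset\cA\subset\cE,
\]
where $\cE$ and $\cA$ are the bundles with fibers $\fs_{r+1}$ and $\fa_{r+1}$, and $\cK=\ker(\tau-\sigma)$. Here $\cA$ is the zero locus of a section of $N$; let $t\in H^{2g+2}_\cA(\cE)$ be its Thom class. Define
\begin{equation}\label{e}
e=t\cup(\tau-\sigma)^*[0]\in H_\cK^{2g+2+2rn}(\cE),
\end{equation}
where $[0]$ is the class of the zero section of $\fs_r$. We write $\cK_r=\cK\times_\cS Y$, and $\cK_\infty$ for the functor of odd endomorphisms.

\begin{lemma}\label{lem:linear}
Suppose $g+1\le r\le\infty$. Let $S\to S/I$ be a square-zero extension of rings over $Y$, with $I$ killed by the ideal of $Y_{\rm red}$.
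\begin{enumerate}
\item The cokernel of $\tau-\sigma:\fa_{r+1}(I)\to\fs_r(I)$ is $N\otimes I$, compatibly with truncation. In particular, the obstruction to lifting a point of $\cK_r(S/I)$ depends only on its image in $\cK_{g+1}$.
\item For finite $r$, projection to the last Witt coordinate is an isomorphism on the kernel, and the kernel maps to zero in $\fs_{r-g-1}(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $W(I)$ addition is coordinatewise and $\varphi=0$. By \eqref{sigma} the map is
\[
(x_i)_{i\le r}\mapsto(x_i-\iota\,\mathrm{pr}\,x_{i+1})_{i<r},
\]
where $\mathrm{pr}$ is the projection to $N$, the map $\iota$ is induced by $U$, and we suppress Frobenius twists. Its source is defined by $\mathrm{pr}\,x_0=0$. At a point of $Y_{\rm red}$, the operator $\pi\sigma$ on odd endomorphisms is integral of slope one, and its reduction is $\iota\circ\mathrm{pr}$. Hence $\nu=\mathrm{pr}\circ\iota$ is nilpotent, and $\nu^{g+1}=0$. Solving downward from $x_r$, we see that $(b_i)$ is in the image exactly when $\sum_{i\le g}\nu^i\mathrm{pr}\,b_i=0$, and that the kernel is as stated.
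\end{proof}

\begin{lemma}\label{lem:tails}
Work over a quasi-compact part of $Y$, and take $r$ large.
\begin{enumerate}
\item There is a $c$ with the following property. A homogeneous map between the displays of two $\kk$-points that respects $Q$, and is fixed by $\sigma$ modulo $\pi^r$, is congruent modulo $\pi^{r-c}$ to one fixed by $\sigma$.
\item Over any given infinitesimal neighborhood of $Y_{\rm red}$, the identity components of the fibers of $\cK_r$ form an open subgroup $\cK_r^0$, smooth of relative dimension $n$. It maps to zero in $\fs_{r-c'}$, for a $c'$ independent of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The isocrystal of homomorphisms has slope zero, and our lattices are bounded. So the lattice $\Hom(M,M')$ contains a $\sigma$-stable lattice $\mathfrak l$ with $\pi^c\Hom\subset\mathfrak l\subset\pi\Hom$, for a uniform $c$. The map $1-\sigma$ is surjective on every $\pi^i\mathfrak l$, and this gives (1).

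It also shows that the fibers of $\cK_r$ over $\kk$-points have dimension $n$: near the identity, such a fiber is the kernel of the surjection $1-\sigma:\mathfrak l/\pi^{r+1}\Hom\to\mathfrak l/\pi^r\Hom$. By Lemma \ref{lem:linear}(2) the fibers are smooth. Over the reduced base $Y_{\rm red}$, \cite[VI$_{\rm B}$, 4.4]{SGA3} now shows that $\cK_r^0$ is open and smooth, and by (1) it maps to zero in $\fs_{r-c}$.

Suppose (2) holds over one infinitesimal neighborhood, and locally lift $\cK_r^0$ to a smooth scheme $S$ over the next. The tautological point has zero image in $\cK_{g+1}$, so it lifts to $S\to\cK_r^0$. This map has flat source and is an isomorphism modulo a nilpotent ideal, so it is an isomorphism. By Lemma \ref{lem:linear}(2), it suffices to increase $c'$ by $g+2$.
\end{proof}

\subsection{Comparison of virtual classes}

Let $Z_r=z+\cK_r^0|_Z\subset\cK_r$, with its projections $p:Z_r\to Z$ and $\rho:Z_r\to\cK$.

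\begin{proposition}\label{prop:display}
For large $r$, the subscheme $Z_r$ is open in $\cK_r$, the maps $p$ and $\rho$ are smooth of relative dimension $n$, and $\rho^*e=p^*[Z]^\vir$ in the Borel--Moore homology of $Z_r$.
\end{proposition}

\begin{proof}
Lemmas \ref{lem:proper} and \ref{lem:tails} show that $p$ is smooth. Let $S\to S/I$ be a small extension of Artinian local rings, and let $x\in\cK_r(S)$ reduce into $Z_r$. Over $S/I$, the points $x$ and $z$ have the same image in $\cK_{g+1}$. Since $x$ lifts to $S$, so does the endomorphism $z$, by Lemma \ref{lem:linear}(1). Thus $x\in Z_r(S)$. This proves that $Z_r$ is open, and $\rho$ is smooth because $Y\to\cS$ is formally smooth.

By purity, $e$ is a Borel--Moore class on $\cK$. By \eqref{e} it is the class of the refined intersection of $\tau-\sigma:\cA\to\fs_r$ with the zero section. Normal cones commute with flat base change, so
\[
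\rho^*e=\{c(\Lie\,\fs_r)\cap s(Z_r,\cA|_Y)\}_n .
\]
Let $N'$ be the normal bundle of $Z_r$ in $\cA|_Z$; both are smooth over $Z$. The normal cone of $Z_r$ in $\cA|_Y$ is an extension of the pullback of that of $Z$ in $Y$ by $N'$. Hence $s(Z_r,\cA|_Y)=c(N')^{-1}\cap p^*s(Z,Y)$. On the reduced scheme, Lemma \ref{lem:linear} gives an exact sequence $0\to N'\to\Lie\,\fs_r\to N\to0$, and the claim follows.
\end{proof}

\section{Passage to the special fiber}\label{s:special}

We now rewrite $e$ using only perfect schemes over $\kk$.

\subsection{Preliminaries on v-stacks}

For a stack $\cY$ over $\breve\co$, let $\cY^\diamond\to\Spd\breve\co$ be the v-stack whose $(R,R^+)$-points are, locally, untilts $R^\sharp$ together with a point of $\cY(R^{\sharp+})$. Using $R^\sharp$ in place of $R^{\sharp+}$ gives $\cY^\lozenge$. Sheaves and cohomology classes pull back from $\cY$ to both \cite[\S 27]{Sch}. We need three facts.

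\begin{enumerate}
\item[(V1)] For $\cY$ of finite type over $\kk$, pullback to $\cY^\diamond$ preserves the cohomology of constructible complexes with supports in a closed subset.
\item[(V2)] Pullback along a fibration in countable products of closed balls preserves cohomology with supports. So does pullback along a gerbe under a group of this form.
\item[(V3)] Let $\cY'=T^\diamond\times\cY^\diamond$, with $T$ of finite type over $\kk$ and $\cY$ smooth over $\breve\co$. If $\Sigma$ is closed in the special fiber $\cY'_\kk$, then cup product with the divisor class $\cl(\pi)$ is an isomorphism $H^{i-2}_\Sigma(\cY'_\kk)\cong H^i_\Sigma(\cY')$.
\end{enumerate}
For (V1), the comparison of \cite[\S 27]{Sch} reduces us to cohomology without supports. By \cite[Theorem 19.5]{Sch} we may extend scalars to an algebraically closed nonarchimedean field, and then \cite[Theorem 3.5.13]{Hub} applies. Fact (V2) follows from the acyclicity of the ball by a limit argument and descent. For (V3), alterations and descent reduce us to smooth $T$. Smooth base change then reduces us to $\Spd\breve\co$, which is covered by \cite[\S 27]{Sch}.

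Let $\xi$ generate the kernel of $\theta:W(R^+)\to R^{\sharp+}$. The map $\theta$ lifts to a $\varphi$-equivariant map $\theta_W:W(R^+)\to W(R^{\sharp+})$, and $\theta_W(\xi)=\mathsf V(\epsilon)$ for a unit $\epsilon$. Put
\[
\xi_i=\xi\,\varphi^{-1}(\xi)\cdots\varphi^{1-i}(\xi).
\]
By induction $\theta_W(\xi_i)$ is $\mathsf V^i$ of a unit, and so $W(R^+)/\xi_i\cong W_i(R^{\sharp+})$. On the special fiber, $\theta_W$ is the identity and $(\xi_i)=(\pi^i)$.

\subsection{A secondary class}\label{ss:u}

Let $\cU$ be the perfect stack of pairs $(M,x)$, where $M$ is a graded projective $W(S)$-module of rank $(h,h)$, and $x$ consists of maps $x_0:M_0\to M_1$ and $x_1:M_1\to M_0$ with $\det(x_1x_0)\in\pi^mW(S)^\times$. Each $\det x_i$ then has locally constant order. Let
\[
\cU^\flat\to\cU^\diamond\times\Spd\breve\co
\]
be the bundle of graded submodules $\xi M\subset Q\subset M$ with $M/Q$ projective of rank $(a,a+1)$ over $R^{\sharp+}$. Its special fiber comes from a bundle $\cU^Q\to\cU$ of products of Grassmannians.

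On $\cU^\flat$ the condition $xQ\subset Q$ is the vanishing of a section of $N$. Its Thom class is $t=t_0\cup t_1$, with one factor for each $x_i$. If $x_0Q_0\subset Q_1$, then $\theta(x_0)$ maps a summand of rank $h-a$ into one of rank $h-a-1$. This gives $\theta(\det x_0)=0$, and hence $\pi=0$ in $R^\sharp$. By (V1)--(V3) we may therefore write $t_0=\cl(\pi)\cup u_0$ for a unique class $u_0$ on $\cU^Q$, supported where $x_0Q_0\subset Q_1$. Let $u_1$ be the restriction of $t_1$ to the special fiber. Then
\begin{equation}\label{u}
t=\cl(\pi)\cup u,\qquad u=u_0\cup u_1\in H^{2g}_{\{xQ\subset Q\}}(\cU^Q).
\end{equation}
The class $u_i$ is pulled back from the stack that remembers only $x_i$ and $Q$. The degrees are
\begin{equation}\label{degrees}
\deg u_0=g+(h-1),\qquad\deg u_1=g-(h-1).
\end{equation}

Over a $\kk$-point of $\cU$, the matrix $x$ has entries in $\breve\co$, and $\cU^\flat$ comes from a product of Grassmannians over $\breve\co$. The restriction of $u$ to this fiber is thus the localized top Chern class of the algebraic section $x$ of $N$.

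\subsection{Contraction}

The next lemma is Varshavsky's argument \cite[\S 2]{Var}, stated for diagonal classes rather than for their traces.

\begin{lemma}\label{lem:contract}
Let $\chi:\cM\to\mathbb A^b$ be a morphism of $\kk$-varieties, and let $i:V\to\cM$ be the fiber over $0$. Let $\cN\subset\cM\times\cM$ be the locus where $\chi(x')=\Fr\,\chi(x)$ and $\chi(x)$ is not a nonzero $\mathbb F_q$-point. Then $\delta_\cM|_\cN$ is the image of $\delta_V$ under
\[
H^0_\Delta(V\times V,\omega_V\boxtimes\Lambda)=H^0_\Delta(\cN,\mathrm{pr}_1^*i_*\omega_V)\to H^0_\Delta(\cN,\mathrm{pr}_1^*\omega_\cM).
\]
The same holds equivariantly for an algebraic group acting on $\cM$ and preserving $\chi$.
\end{lemma}

\begin{proof}
Consider the families over the $t$-line
\[
\widetilde\cM=\{(x,v,t):\chi(x)=tv\},\qquad
\widetilde\cN=\{(x,x',v,t):(x,x')\in\cN,\ \chi(x)=tv\}.
\]
Let $\Psi$ be the nearby cycles at $t=0$ of a complex pulled back from $\cM$ or $\cN$. This is Verdier specialization. It commutes with duality and exterior products, and it does not change the $*$-restriction or the $!$-restriction to $v=0$ \cite{Ver}. As $\Delta\cap\cN\subset V\times V$, we may compare the two classes after specialization.

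Define $\widetilde\cN\to\widetilde\cM\times_{\mathbb A^1}\widetilde\cM$ by $v'=t^{q-1}\Fr(v)$. At $t=0$ it is the inclusion $\cM_0\times V\to\cM_0\times\cM_0$, where $\cM_0=V\times\mathbb A^b$. The class $\delta_\cM$ specializes to the diagonal class of the identity of $\Psi\Lambda$. Its restriction to $\cM_0\times V$ corresponds to the restriction map $\Psi\Lambda\to(\Psi\Lambda)|_V=\Lambda_V$. It is therefore the image of $\delta_V$ under the dual map $\omega_V\to\Psi\omega_\cM$, which is the specialization of $i_*\omega_V\to\omega_\cM$. Every step is equivariant.
\end{proof}

\subsection{Changing the truncation}

Fix $r_0>m$ and $r\ge2r_0$. For an odd matrix $x$, let $\chi(x)$ be the characteristic polynomial of $x_1x_0$. Then $\chi(\sigma x)=\varphi\chi(x)$. Let $V\subset\fs_{r,\kk}$ be the locus where $\chi\equiv P \pmod{\pi^{r_0}}$, and let $V^+\subset\fs_{r+1,\kk}$ be its preimage. Let $V^+_\cS\subset\cE_\kk$ be the associated bundle, and put $\cK_P=\cK\cap V_\cS^+$.

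The class $u$ descends to $V_\cS^+$, as truncation has affine spaces as fibers. The smooth map $V_\cS^+\to[V/G(W_r)]$ identifies $\omega_{V^+_\cS}$ with $\tau^*\omega_V[2g]$. We thus obtain
\[
e_V=u\cup(\tau,\sigma)^*\delta_V\in H_0(\cK_P).
\]

\begin{proposition}\label{prop:special}
The subset $\cK_P$ is open and closed in $\cK$, and $e=e_V$ on it.
\end{proposition}

\begin{proof}
\emph{Step 1: a perfectoid cover.} Let $\cE^\flat$ be the v-stack of $(M,Q,\dot F,x)$. Here $M$ is a graded module over $W(R^+)$ and $\xi M\subset Q\subset M$, as in \S\ref{ss:u}; the map $\dot F:\varphi^*Q\cong M$ is odd; and $x$ lies in the module $\fs(M)$ of odd endomorphisms. On the locus $\cA^\flat$ where $xQ\subset Q$, put $\sigma(x)=\dot F\varphi^*(x)\dot F^{-1}$.

Base change along $\theta_W$ defines a map $\cE^\flat\to\cE^\diamond$ compatible with $\sigma$. In an adapted basis, it sends the matrix $U$ of $\dot F$ to $\theta_W(U)\,\mathrm{diag}(1,\epsilon^{-1})$. It is surjective on the matrices $U$, on the matrices $x$, and on changes of basis, and in each case the fibers are products of balls. So (V2) applies to it.

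Remove from $\cE$ the closed part of the special fiber where $\chi$ modulo $\pi^{r_0}$ is rational over $\mathbb F_q$ but different from $P$. Let $\Omega\subset\cE^\flat$ be the preimage of what remains.

\emph{Step 2: solutions lie in the special fiber.} For a product $D$ of factors $\pi$ and $\varphi^{-i}(\xi)$, let $\cK(D)\subset\Omega\cap\cA^\flat$ be the closed locus where $\sigma x\equiv x\pmod D$. We claim that $\cK(\pi^{r_0})$ and $\cK(\xi_{r_0})$ lie in the special fiber. Consider a geometric point whose untilt has characteristic zero, and put $b=\det(x_1x_0)$. We saw in \S\ref{ss:u} that $\theta(b)=0$.

On $\cK(\pi^{r_0})$, the polynomial $\chi(x)$ is $\varphi$-invariant modulo $\pi^{r_0}$, and so is congruent to $P$. Then $b$ is $\pi^m$ times a unit, which contradicts $\theta(b)=0$.

On $\cK(\xi_{r_0})$, the same reasoning over the residue field shows that the reduction of $b$ has order $m$. On the other hand, $\varphi(b)\equiv b\pmod{\xi_{r_0}}$ gives $\theta\varphi^i(b)=0$ for $0\le i\le r_0$. These are ghost components of $\theta_W(b)$, so $\theta_W(b)\in\mathsf V^{r_0+1}W$. The reduction of $b$ then has order greater than $r_0$, a contradiction.

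Since $\cK(\xi_r)$ is the preimage of $\cK$ in $\Omega$, no point of $\cK$ of characteristic zero specializes into $\cK_P$. This proves the first assertion. By (V1)--(V3), it suffices to prove the second after pullback to $\Omega$.

\emph{Step 3: exchange of moduli.} If $D'$ divides $D$, then $D'\fs(M)/D\fs(M)$ is an iterated ball bundle over the connected stack of triples $(M,Q,\dot F)$. The Thom class of its zero section is unique up to a scalar. We normalize it on the special fiber, where the bundle is $\pi^i\fs/\pi^{i'}\fs$, by using Witt coordinates. With this normalization, Thom classes are multiplicative for every factorization of $D$.

Pulling back by $x-\sigma x$ gives classes $[D',D]\in H^*_{\cK(D)}(\cK(D'))$. Put $e(D)=t\cup[1,D]$, so that $e(D)=e(D')\cup[D',D]$. If $D'$ is $\pi^{r_0}$ or $\xi_{r_0}$, then by Step 2 the class $[D',D]$ is computed on the special fiber. It therefore depends only on the number of factors of $D$. Using this once for each choice of $D'$, we find
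\begin{equation}\label{exchange}
e(\xi_r)=e(\xi_{r_0}\pi^{r-r_0})=e(\pi^r).
\end{equation}
The left side is the pullback of $e$.

\emph{Step 4: contraction.} The right side of \eqref{exchange} is $t\cup(\tau,\sigma)^*\delta_\cM$, where $\cM=\fs_{r,\kk}$, and $\tau$ and $\sigma$ are now followed by reduction modulo $\pi^r$. The map $(\tau,\sigma)$ factors through $[\cN/G(W_r)]^\diamond$, for the space $\cN$ that Lemma \ref{lem:contract} attaches to $\chi$ modulo $\pi^{r_0}$, with $P$ as origin. We may therefore replace $\delta_\cM$ by the image of $\delta_V$. The coefficient sheaf of $\delta_V$ is supported on $\tau^{-1}(V)$, so only the restriction of $t$ to $\tau^{-1}(V)$ matters. That locus maps to $\cU^\flat$, and there $t=\cl(\pi)\cup u$ by \eqref{u}. Thus $e=\cl(\pi)\cup e_V$, which is the required equality of Borel--Moore classes.
\end{proof}

\section{The Lefschetz formula}\label{s:lefschetz}

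\subsection{Statement}\label{ss:lefschetz}

The map $\cX\to\cU$ pulls $u$ back to a class in $H^{2g}_{\mathcal C}(\mathbf G)$. Define
\[
\mathbf T(\alpha)=\tau_*(u\cup\sigma^*\alpha),\qquad
\lambda=u\cup(\tau,\sigma)^*\delta_\cX\in H_0(Z),
\]
for $\alpha\in H^*(\cX)$. By Lemma \ref{lem:proper} and the Lefschetz--Verdier formula \cite[\S 1.2]{Var},
\begin{equation}\label{LV}
\Tr(\mathbf T)=\deg\lambda .
\end{equation}
We will show that $\lambda$ and $[Z]^\vir$ differ by a ratio of orientations. We do not compute the ratio here; it is enough to know that it does not involve $z$.

\begin{proposition}\label{prop:kappa}
There are scalars $\kappa_r(y)\in\Lambda^\times$, defined for $y\in Y(\kk)$ and $r$ large, that depend only on $r$ and the $J$-orbit of $y$, and have the following property. For every admissible $z$ and all sufficiently large $r$, the function $\kappa_r$ is locally constant on $Z(z)$, and $\lambda=\kappa_r\cdot[Z]^\vir$.
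\end{proposition}

\subsection{Truncations}

We keep only the open and closed part of $V$ where $\det x_1$ has order $j$. It contains $\cK_P$, by the count of colengths in Lemma \ref{lem:proper}. Let $V_\infty$ be its preimage in the perfect scheme of odd matrices over $W$.

Take $r_0$ large. For a perfect $\kk$-algebra $S$ and a monic polynomial $P'\equiv P\pmod{\pi^{r_0}}$ over $W(S)$, Hensel's lemma gives a unique $v(P')\in W(S)[\gamma]$ near $1$ with $P'(\gamma v(P')^2)=0$. The element $\gamma v(P')^2$ again generates $W(S)[\gamma]$. Let $\widetilde V$ be the space of pairs $(b,P')$, where $b$ is a graded basis of a lattice in $\cX_j$, taken modulo $\Gamma$.

\begin{lemma}\label{lem:torsor}
The map $\widetilde V\to V_\infty$ sending $(b,P')$ to the matrix of $z\,v(P')$ in the basis $b$ is a $\cT^+$-torsor.
\end{lemma}

\begin{proof}
Dividing by $v(P')$, we may assume $P'=P$. The fiber over $(M,x)$ is the space of $L$-linear trivializations of $M_0[1/\pi]$, modulo $\Gamma$. For a suitable $c$, the $\co_L$-stable lattices between $M_0$ and $\pi^{-c}M_0$ form a proper cover of the base. Over this cover they are line bundles over $\co_L\otimes W$. So trivializations exist v-locally, and we conclude by v-descent for such line bundles \cite[Theorem 4.1]{BS}.
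\end{proof}

By a \emph{truncation} we mean a map from $\widetilde V$ to a perfect algebraic space of finite type that is an inverse limit of smooth affine surjections. Thus $V$ and $V^+$ are truncations.

A map $V_2\to V_1$ between truncations is cohomologically smooth. Indeed, it is universally locally acyclic because $\widetilde V\to V_1$ and the surjection $\widetilde V\to V_2$ are. On each fiber the constant sheaf is dualizing, as may be checked after pullback to $\widetilde V$. The dualizing complex of the fiber is then invertible, by uniqueness \cite[I, 2.1]{SGA5}. Consequently
\begin{equation}\label{relative}
\delta_{V_2}=\delta_{V_1}\cup\delta_{V_2/V_1},\qquad
\delta_{V_2/V_1}\in H^0_\Delta(V_2\times_{V_1}V_2,\mathrm{pr}_1^*\omega_{V_2/V_1}),
\end{equation}
and these relative diagonal classes are multiplicative in towers.

Let $V'$ be the truncation that remembers the lattice, the basis $b$ modulo $\pi^r$, and $P'$ modulo a high power of $\pi$. Define $V'^+$ in the same way, with $b$ modulo $\pi^{r+1}$ and the same precision for $P'$. There are maps $V'\to V$ and $V'^+\to V^+$. Given a display $M$ with a basis, we view $b$ as a map $M[1/\pi]\to\mathbf D$. On the locus where $z$ preserves $bQ$, the map $\sigma$ lifts to
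\[
\sigma(b,P')=(\dot F_{\mathbf D}\circ b\circ\dot F_M^{-1},\ \varphi P').
\]
Over $\cS$ this descends to a partially defined map from $V'^+$ to $V'$. We obtain a class $e_{V'}=u\cup(\tau,\sigma)^*\delta_{V'}$ on the locus $\tau=\sigma$ in $V'^+_\cS$.

\begin{lemma}\label{lem:V'}
The part $P'=P$ of this locus is open and closed. It is isomorphic to $Z^{\rm perf}$, and $e_{V'}=\lambda$ on it.
\end{lemma}

\begin{proof}
A point of $V'^+_\cS$ consists of $(M,Q)\in\mathbf G$, an odd isomorphism $U:\varphi^*Q/\pi^r\cong M/\pi^r$, and $P'$. The support of $u$ does not depend on $P'$, which ranges over an affine space, so $u$ is pulled back from $\mathbf G$. Write $\delta_{V'}=\delta_\cX\cup\delta_{V'/\cX}$. The first factor gives the pullback of $\lambda$. Over its support, the second factor is the Thom class of the equations $U=\dot F$ and $P'=\varphi P'$. Near $P'=P$ these cut out a section transversally.
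\end{proof}

\subsection{Proof of Proposition \ref{prop:kappa}}

Form $Z_r\times_\cK Z^{\rm perf}$. Its second projection is smooth, being a base change of $\rho$, and has a diagonal section. Let $Z'$ be the open union of the components of the fibers that meet this section.

A point of the fiber over $y$ is a point $y'\in Z$ with an isomorphism between the truncated displays of $y'$ and $y$. By Lemma \ref{lem:tails}(1), $y'$ lies in the finite set $Jy\cap Z$. Hence the two projections $Z'\to Z$ agree; call them $p'$. The fiber of $p'$ is the identity component of the automorphism group of the truncated display of $y$. It is unipotent, again by Lemma \ref{lem:tails}(1), and so $p'^*$ is injective on Borel--Moore homology. We orient $p'$ by the scheme structure on the fibers of $Y\to\cS$.

By Lemma \ref{lem:V'}, the pullback of $e_{V'}$ to $Z'$ is $p'^*\lambda$. By \eqref{relative} and Propositions \ref{prop:display} and \ref{prop:special}, it is also obtained by pulling $[Z]^\vir$ back to $Z_r\times_{V^+_\cS}V'^+_\cS$ and multiplying by $(\tau,\sigma)^*\delta_{V'/V}$. Both this space and $Z'$ are cohomologically smooth over $Z$. By relative purity, the last class is a locally constant multiple $\kappa$ of the Thom class of $Z'$, and $\kappa$ may be computed on fibers. Thus $\lambda=\kappa[Z]^\vir$. It remains to show that $\kappa(y)$ does not depend on $z$.

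Fix $y\in Z(\kk)$ and a basis of its display. Then $\widetilde V$ has a base point and a partially defined map $\sigma$ fixing it. For a truncation $V_1$, choose a finer one $V_1^+$ such that $\sigma$ descends to a partially defined map $V_1^+\to V_1$. Let $\mathrm{Fix}(V_1)\subset V_1^+$ be the locus $\tau=\sigma$, and let $\mathcal L(V_1)$ be the space of germs at the base point of maps
\[
\omega_{V_1^+/V_1}|_{\mathrm{Fix}(V_1)}\to\omega_{\mathrm{Fix}(V_1)} .
\]
This space is independent of $V_1^+$. Cup product with $(\tau,\sigma)^*\delta_{V_2/V_1}$ defines maps $\mathcal L(V_1)\to\mathcal L(V_2)$, compatibly in towers. The spaces $\mathcal L(V)$ and $\mathcal L(V')$ are lines, with generators given by Witt coordinates and the orientations of $p$ and $p'$. In these generators, the map $\mathcal L(V)\to\mathcal L(V')$ is multiplication by $\kappa(y)$.

Because $y$ is isoclinic, $\sigma$ preserves arbitrarily small lattices of endomorphisms. Choose such a lattice $\mathfrak l\subset\pi^{r+1}\fs(M)$, and put $V_1=V_\infty/\mathfrak l$. Let $V_2$ be obtained from $\widetilde V$ by taking $b$ modulo a small $\sigma$-stable congruence subgroup of $G(W)$, and truncating $P'$. We may choose $V_2$ to refine both $V_1$ and $V'$.

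For these two truncations we can take $V_i^+=V_i$, and the base point is an isolated fixed point. Thus $\mathcal L(V_1)=\mathcal L(V_2)=\Lambda$. The map between them is the local term of $\sigma$ on the constant sheaf of the fiber of $V_2\to V_1$. On that fiber $\sigma$ is the Frobenius endomorphism of an $\mathbb F_q$-structure, so the local term is $1$. It follows that $\kappa(y)$ is the ratio of the two maps
\[
\mathcal L(V)\to\mathcal L(V_1)=\Lambda,\qquad\mathcal L(V')\to\mathcal L(V_2)=\Lambda .
\]
The same argument shows that they do not depend on the choices of $V_1$ and $V_2$.

The first map involves only the equation $\sigma x\equiv x\pmod{\pi^r}$ near $x=z$. Translation by $z$ identifies this with the same equation near $0$. The map is nonzero, because the Lang map $1-\sigma$ is \'etale. The second map involves only the equation $\sigma b\equiv b\pmod{\pi^r}$ near the identity of $G(W)$. Both therefore depend only on $r$ and on the display of $y$. \qed

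\section{Traces on affine Springer fibers}\label{s:trace}

In this section we compute $\Tr(\mathbf T)$. Until the last step, $L=F[\gamma]$ may be any \'etale algebra of degree $h$, with $\Gamma$ generated by uniformizers of the factors of $\breve L$.

\subsection{Operators from the Satake category}

By geometric Satake \cite[Theorem 0.3]{Zhu1}, a representation $B$ of $\widehat G=\GL_h$ gives a complex $B(M,M')$ on pairs of lattices, and tensor product corresponds to convolution. The exterior power $\wedge^i$ is the constant sheaf on the lattices $\pi M\subset M'\subset M$ of colength $i$, shifted by $i(h-i)$. The symmetric power $S^i$ has one-dimensional weight spaces. It is the constant sheaf on all $M'\subset M$ of colength $i$, shifted by $i(h-1)$. Put
\[
\cH(B)=H^*\big(\Gamma\backslash\Gr,\ B(M,\gamma M)\big).
\]
This is finite dimensional, and $\cH(S^i\otimes S^{m-i})$ is $H^*(\Gamma\backslash\cX_i)$ shifted by $m(h-1)$.

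The rotation $(M,M')\mapsto(M',\gamma M)$ gives natural isomorphisms $c:\cH(A\otimes B)\cong\cH(B\otimes A)$, multiplicative in $A$. A morphism $\vartheta:A\otimes B\to B'\otimes A$ therefore defines an operator $[\vartheta]$, the composite
\begin{equation}\label{four}
\begin{split}
\cH(B)\to\cH(A^\vee\otimes A\otimes B)&\xrightarrow{\vartheta}\cH(A^\vee\otimes B'\otimes A)\\
&\xrightarrow{c}\cH(B'\otimes A\otimes A^\vee)\to\cH(B').
\end{split}
\end{equation}
For $A=\wedge^i$, the unit and counit are pullback to, and integration over, a Grassmannian. So, up to sign, $[\vartheta]$ pulls a class back from a sublattice $Q\subset M$, applies the kernel of $\vartheta$, and integrates over $Q$.

The construction \eqref{four} is dinatural in $A$ and compatible with composition. By the Peter--Weyl theorem, sending $\vartheta$ to the function $x\mapsto\mathrm{tr}_A(\vartheta\circ x_A)$ gives an isomorphism
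\[
\bigoplus_{A\ \mathrm{irreducible}}\Hom_{\widehat G}(A\otimes B,B'\otimes A)\cong\mathfrak A(B,B'):=\big(\co(\widehat G)\otimes\Hom(B,B')\big)^{\widehat G}.
\]
Thus conjugation-equivariant functions $\widehat G\to\Hom(B,B')$ act from $\cH(B)$ to $\cH(B')$, compatibly with pointwise composition. This is the description of the categorical trace in \cite[\S 3]{Zhu2}. Constant functions act by functoriality. Taking for $\vartheta$ the identity of $A\otimes B\otimes A$ shows that $c^{-1}$ is given by the function $x\mapsto\mathrm{swap}\circ x_A$.

\subsection{Unipotence}

\begin{proposition}\label{prop:unipotent}
For each $m$ there is a scalar $\varepsilon\in\Lambda^\times\subset\widehat G$, independent of $\gamma$, with the following property. If $B$ is homogeneous of degree $m$, then the ideal $\mathfrak I=\{\phi:\phi(\varepsilon)=0\}$ of $\mathfrak A(B,B)$ acts nilpotently on $\cH(B)$.
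\end{proposition}

\begin{proof}
Let $C$ be a completed algebraic closure of $\breve F$. Over $\Spd\co_C$, consider the local Hecke stack for the divisor $\pi\xi$ \cite[VI.1]{FS}. Each $A$ extends, monoidally, to a universally locally acyclic complex $A^\xi$ on modifications along $\xi$ \cite[VI.6.7]{FS}. Each $B$ gives a constant family $B^\pi$ on modifications along $\pi$.

As in the proof of that result, a universally locally acyclic complex over $\Spd\co_C$ is the derived pushforward of its restriction to $\Spd C$. Over $\Spd C$ the two divisors are disjoint, so that $A^\xi*B^\pi=B^\pi*A^\xi$. This isomorphism therefore extends uniquely. On the special fiber it gives
\[
\vartheta_{A,B}:A\otimes B\cong B\otimes A,
\]
natural and multiplicative in both variables.

For fixed $A$, such a structure is a conjugation-equivariant action of $\co(\widehat G)$ on $A$. If $A$ is irreducible, the support of this action is a finite conjugacy class, and the action is evaluation at a central element. By multiplicativity in $A$, there is thus a $\zeta\in\Lambda^\times$ such that $\vartheta_{\wedge^i,B}=\zeta^{im}\cdot\mathrm{swap}$. The operator $S_i=[\vartheta_{\wedge^i,B}]$ is then given by the scalar function $\zeta^{im}\,\mathrm{tr}(x\mid\wedge^i)$.

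Let $\cN$ be the stack of projective $W(S)$-modules $M$ of rank $h$, with an automorphism of $M[1/\pi]$ having the characteristic polynomial of $\gamma$. The proof of Lemma \ref{lem:torsor} shows that $\cN=[\cT^+\backslash(\Gamma\backslash\Gr)]$. All maps in \eqref{four} are $\cT$-equivariant, so $S_i$ acts on $H^*(\cN,B)$. We claim that it acts there by the scalar
\[
\chi_i=(-1)^{i(h-i)}\tbinom hi .
\]

Let $\cN'\to\Spd\co_C$ be the stack of bundles on the completion along $\pi\xi$, with an automorphism away from $\pi\xi$ having the same characteristic polynomial. Completion along $\pi$ maps $\cN'$ to $\cN^\lozenge$. A class $\alpha\in H^*(\cN,B)$ thus pulls back to $H^*(\cN',B^\pi)$. The four steps of \eqref{four} make sense on $\cN'$ with $A^\xi$ in place of $A$, and they commute with restriction to the fibers. Let $\alpha'$ be the result of applying them to $\alpha$, with $A=\wedge^i$.

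On the special fiber, $\alpha'=S_i\alpha$. On the generic fiber, the four steps do not alter the completion along $\pi$. There $\alpha'$ is $\alpha$ times the Lefschetz number of the automorphism on the Grassmannian of the fiber at $\xi$, with coefficients in $\Lambda[i(h-i)]$. As $\GL_h$ is connected, this number is the Euler characteristic $\chi_i$.

Now pull $\alpha'$ back along the extension of scalars $\cN^\diamond\times\Spd\co_C\to\cN'$. By local acyclicity, \cite[Theorem 19.5]{Sch}, and (V1),
\[
H^*(\cN^\diamond\times\Spd\co_C,B)=H^*(\cN^\diamond\times\Spd C,B)=H^*(\cN,B).
\]
The two fibers of $\alpha'$ therefore agree, which proves the claim.

The group $\cT^+$ is an extension of a torus by a pro-unipotent group. Applying the Gysin sequence once for each factor $\mathbb G_m$ shows that $S_i-\chi_i$ is nilpotent on $\cH(B)$. Put $\varepsilon=(-1)^{h-1}\zeta^{-m}$. The central functions $\mathrm{tr}(x\mid\wedge^i)-\varepsilon^i\binom hi$ then act nilpotently. Writing $x=\varepsilon(1+\nu)$, the quotient of $\mathfrak A(B,B)$ by these functions is the algebra of equivariant $\End(B)$-valued functions on the cone of nilpotent $\nu$. This algebra is finite dimensional and graded by degree in $\nu$. The image of $\mathfrak I$ is its part of positive degree, which is nilpotent.
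\end{proof}

\subsection{Calculation of the trace}

\begin{proposition}\label{prop:trace}
For admissible $z$, we have $\Tr(\mathbf T)=\binom{h-1}a\partial(\gamma)$.
\end{proposition}

\begin{proof}
A point of $\mathcal C$ is a diagram of inclusions
\[
\begin{matrix}M_0&\supset&zM_1&\supset&\gamma M_0\\ \cup&&\cup&&\cup\\ Q_0&\supset&zQ_1&\supset&\gamma Q_0 .\end{matrix}
\]
The class $u_1$ is supported on the space of left squares, and $u_0$ on the space of right squares. By proper base change and adjunction, such a class is a morphism from the convolution along the left and bottom edges to the convolution along the top and right edges. By \eqref{degrees} both morphisms have degree zero. We obtain maps of representations
\[
\vartheta_1:\wedge^a\otimes S^{j+1}\to S^j\otimes\wedge^{a+1},\qquad
\vartheta_0:\wedge^{a+1}\otimes S^j\to S^{j+1}\otimes\wedge^a .
\]
Let $\vartheta:\wedge^a\otimes S^{j+1}\otimes S^j\to S^j\otimes S^{j+1}\otimes\wedge^a$ be their composite. Its kernel is $u$, integrated over $Q_1$. The element $\beta$ acts trivially on $H^*(\cX)$, because $\cT/\Gamma$ is connected. The description of $\sigma$ in \S\ref{ss:springer} now gives
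\[
\mathbf T=\mathbf T'\circ\Fr,\qquad\mathbf T'=\pm[\vartheta]\circ c^{-1},
\]
as operators on $\cH(S^j\otimes S^{j+1})$, where $\Fr$ is pullback by $\varphi$.

By Pieri's rule, the source and target of each $\vartheta_i$ have exactly one irreducible constituent in common. Write the two symmetric powers as polynomials in variables $x_i$ and $y_i$. Up to scalars, the $\vartheta_i$ are then the Koszul maps
\[
\vartheta_1=\sum_i(e_i\wedge{})\,\frac\partial{\partial x_i},\qquad\vartheta_0=\sum_i\iota_i\,y_i,
\]
where $\iota_i$ is contraction. The trace of $\iota_{i'}\circ(e_i\wedge{})$ on $\wedge^a$ is $\delta_{ii'}\binom{h-1}a$. Evaluating at $\varepsilon$, we find
\begin{equation}\label{mod I}
\mathbf T'\equiv c_0\cdot\Pi\pmod{\mathfrak I},\qquad\Pi=\Big(\sum_iy_i\frac\partial{\partial x_i}\Big)\circ\mathrm{swap},
\end{equation}
with a constant $c_0$ that is independent of $\gamma$.

Let $E_i$ be the irreducible representation of highest weight $(m-i,i,0,\dots,0)$; if $h=1$, put $E_i=0$ for $i>0$. Then $S^j\otimes S^{j+1}=\bigoplus_{i\le j}E_i$. The highest weight vector of $E_i$ is $(x_1y_2-x_2y_1)^ix_1^{j-i}y_1^{j+1-i}$, and $\Pi$ multiplies it by $(-1)^i(j+1-i)$.

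To find $c_0$, take $\gamma=(\pi^m,w)\in F\times F'$, where $F'/F$ is unramified of degree $h-1$, and the unit $w$ generates its residue field. If $h=1$, omit $F'$. Then $\cX$ is a point, and only $E_0$ contributes to its cohomology. By \eqref{mod I} and Proposition \ref{prop:unipotent}, $\mathbf T'=c_0(j+1)$.

On the other hand, $\mathbf T'$ is the degree of $u$ on the fiber of $\mathbf G$, which we compute as at the end of \S\ref{ss:u}. On the zero scheme of $x$, both $\Fil_i$ are stable under $\gamma$. They are therefore sums of its eigenlines, and they contain the same eigenlines with unit eigenvalue. By their ranks, $\Fil_1$ is a sum of $h-a-1$ of these, and $\Fil_0$ contains the remaining eigenline as well. The only other equation is $\pi^{j+1}=0$. The zero scheme thus has length $\binom{h-1}a(j+1)$, and $c_0=\binom{h-1}a$.

Now return to admissible $z$. Frobenius acts trivially on the Satake category of the split group $\GL_h$, up to a Tate twist depending only on the degree. Hence $\Fr$ acts on each $\cH(E_i)$, compatibly with the decompositions $S^i\otimes S^{m-i}=\bigoplus_{i'\le i}E_{i'}$, and it commutes with $\mathfrak A$. By Proposition \ref{prop:unipotent}, the error term in \eqref{mod I} contributes nothing to the trace.

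As in the proof of Lemma \ref{lem:proper}, we have $(\Gamma\backslash\cX_i)(\mathbb F_q)=\pi_L^\Z\backslash\cX_i(\mathbb F_q)$, which has $N_i$ elements. By the Grothendieck--Lefschetz formula, the trace of $\Fr$ on the summand $\cH(E_i)$ of $H^*(\cX)$ is $N_i-N_{i-1}$, where $N_{-1}=0$. Therefore
\[
\Tr(\mathbf T)=\binom{h-1}a\sum_{i=0}^j(-1)^i(j+1-i)(N_i-N_{i-1})=\binom{h-1}a\,\partial(\gamma).\qedhere
\]
\end{proof}

\section{Proof of the main theorems}\label{s:end}

\subsection{An example}

\begin{lemma}\label{lem:example}
There is an admissible $z_0$ for which $Z$ has a single point $y_0$, and $\deg[Z]^\vir=\Tr(\mathbf T)=\binom{h-1}a$.
\end{lemma}

\begin{proof}
Let $L=F[\gamma]$ with $\gamma^h=\pi$. On $\breve L\oplus\breve L$, let $z_0$ act by $\gamma$ from degree $0$ to degree $1$, and by the identity in the other direction. Put $\dot F=z_0\gamma^{-a-1}\varphi$. This isocrystal with $K$-action is isoclinic, with the same height and slope as $\mathbf D$, and so is isomorphic to it. Here $m=1$ and $\co[\gamma]=\co_L$. Thus $Z$ has one point, $\partial(\gamma)=N_0=1$, and $\Tr(\mathbf T)=\binom{h-1}a$ by Proposition \ref{prop:trace}.

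The ring $\co_K[z_0]$ is the maximal order in the quaternion division algebra over $L$, and the Dieudonn\'e module is projective over its base change to $\breve\co$. By Grothendieck--Messing theory, as in \cite[3.33]{RZ}, the scheme $Z$ is isomorphic to its local model. The local model classifies $z_0$-stable summands $\Fil_0,\Fil_1\subset S[T]/(T^h-\pi)$ of coranks $a$ and $a+1$. These are generated by monic divisors $f_0$ and $f_1$ of $T^h-\pi$, of degrees $a$ and $a+1$, with $f_0\mid f_1\mid Tf_0$.

Thus $f_1=Tf_0$, and the conditions become $\pi=0$ and $f_0\mid T^{h-1}$. They define the cohomology ring over $\kk$ of the Grassmannian of $a$-planes in $(h-1)$-space. This is a complete intersection of length $\binom{h-1}a$, and so that length is $\deg[Z]^\vir$.
\end{proof}

\subsection{Conclusion}

By \eqref{LV} and Lemma \ref{lem:example}, we have $\kappa_r(y_0)=1$ for all large $r$.

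Let $z$ be any admissible element. The group $J$ acts transitively on the connected components of $Y_{\rm red}$ \cite[Theorem 1.2]{CKV}. So there is a quasi-compact closed subset $\Xi\subset Y_{\rm red}$ that contains $Z_{\rm red}$, and each of whose connected components meets $Jy_0$. For large $i$ we have $\Xi\subset Z(\pi^iz)$. Apply Proposition \ref{prop:kappa} with one $r$ that is large enough for $z$, $\pi^iz$ and $z_0$. Then $\kappa_r$ is locally constant on $\Xi$, and so it equals $1$ there. Hence $\lambda=[Z]^\vir$.

Take for $z$ the element attached to $(\Phi_1,\Phi_2)$. Lemma \ref{lem:virtual} and \eqref{LV} now prove Theorem \ref{thmB}. Proposition \ref{prop:trace} then gives
\begin{equation}\label{final}
I(\Phi_1,\Phi_2)=\binom{h-1}a\sum_{i=0}^j(-1)^i(m-2i)N_i .
\end{equation}
Together with Lemma \ref{lem:odd} and Proposition \ref{prop:orbital}, this proves Theorem \ref{thmA}. \qed

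\medskip
When $h=1$ every $N_i$ is $1$, and \eqref{final} is Gross's formula $I=(m+1)/2$.

\begin{corollary}\label{cor:integral}
Let $(\Phi_1,\Phi_2)$ be elliptic with $\mathbf s\equiv1\pmod{\pi_L}$, and let $f$ be the residue degree of $L/F$. Define the constant $c(0)$ and the resultant $R(g)$ from its invariant polynomial as in \cite[Theorem A]{HL}, with $K_1=K_2=K$. Then
\[
I(\Phi_1,\Phi_2)=\binom{h-1}a\cdot f\cdot c(0)\int_{\GL_{2h}(\co)}\frac{dg}{|R(g)|}.
\]
\end{corollary}

\begin{proof}
The quaternion algebra generated by the pair also embeds in the algebra $B$ for $d=1$. This gives a pair there with the same invariant polynomial. By \eqref{final} we may thus assume $d=1$. After conjugating the pair by $z$ if necessary, both actions on $\Lie\,\mathscr G$ are strict. The space $Y_1^+$ then meets exactly the components of $X$ of even height, and there are $f$ of these modulo $\pi_L^\Z$. Each contributes the Lubin--Tate intersection number of a conjugate pair, which is given by \cite[Theorem A]{HL}.
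\end{proof}

\end{document}
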